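# Nil-Bohr sets and multiple recurrence along sums with gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Nil$_d$ Bohr$_0$ set is shown to meet every $SG_d$ set, that is, every set formed by those finite sums of terms of an infinite sequence in which fewer than $d$ terms are skipped between successive summands. This answers a question of Host and Kra. We also show that $SG_d$ sets are sets of $d$-fold topological recurrence, and that $SG_{d+1}$ sets are sets of $d$-fold measurable recurrence, for commuting transformations with linear or admissible generalized linear iterates.

## 0. Introduction

Let $P=(p_1,p_2,\dots)$ be a sequence of positive integers, and for a finite set $\alpha\subset\mathbb N$ put $p(\alpha)=\sum_{i\in\alpha}p_i$. The numbers $p(\alpha)$ with $\alpha\neq\emptyset$ form *an IP set*, and those for which $\alpha$ is an interval form *a difference set*. By the pigeonhole principle, any difference set is a set of recurrence for any measure preserving transformation of a probability space. Difference sets do not suffice for multiple recurrence, but IP sets do:

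**Theorem 0.1.** ([FuK1]; see [FuW] for the topological version.) *Let $T_1,\dots,T_d$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$ and let $\mu(A)>0$. Then any IP set contains an $n$ with $\mu(A\cap T_1^{-n}A\cap\dots\cap T_d^{-n}A)>0$.*

The same sets serve here for all $d$. Host and Kra introduced a scale of sets, lying between difference sets and IP sets, which is sensitive to $d$:

**Definition.** (Cf. [HoK1].) A nonempty finite set $\alpha\subset\mathbb N$ is *$d$-connected* if any two consecutive elements of $\alpha$ differ by at most $d$. The set of *sums with gaps* of $P$ is
$$SG_d(P)=\{p(\alpha):\alpha\text{ is $d$-connected}\}.$$
A set of integers is *$SG_d^*$* if it meets $SG_d(P)$ for every infinite sequence $P$ of positive integers.

*A $d$-step nilsystem* is a space $X=\mathcal G/\Gamma$ with the translation by an element $a\in\mathcal G$, where $\mathcal G$ is a nilpotent Lie group of class at most $d$ and $\Gamma$ is a discrete cocompact subgroup. *A Nil$_d$ Bohr$_0$ set* is a set containing $\{n:a^nx\in U\}$ for such a system, a point $x\in X$, and a neighborhood $U$ of $x$.

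For a family $\mathcal F$ of sets, a set $\Lambda$ is *piecewise $\mathcal F$* if, given any intervals in $\mathbb N$ with lengths tending to infinity, there are a member $\Lambda'$ of $\mathcal F$ and arbitrarily long subintervals of these intervals on which $\Lambda$ contains $\Lambda'$. Sums with gaps are tied to nilsystems by the following result:

**Theorem 0.2.** ([HoK1].) *Every $SG_d^*$ set is piecewise Nil$_d$ Bohr$_0$.*

Host and Kra asked in [HoK1] about the opposite direction: *is every Nil$_d$ Bohr$_0$ set an $SG_d^*$ set?* For $d=1$ this is the pigeonhole principle. Both classes of sets were studied further in [HuSY]. The closest result known to us is due to Konieczny ([K]), who proved that every Nil$_d$ Bohr$_0$ set is $SG_k^*$ for some larger $k$, effectively bounded in terms of $d$, and who reached $k=d$ for sets defined by ordinary polynomials modulo 1. We answer the question for all $d$:

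**Theorem 0.3.** *Every Nil$_d$ Bohr$_0$ set is $SG_d^*$.*

Theorems 0.2 and 0.3 together give a purely combinatorial description of piecewise nil-Bohr sets:

**Corollary 0.4.** *A subset of $\mathbb N$ is piecewise Nil$_d$ Bohr$_0$ iff it is piecewise $SG_d^*$.*

Our method is not confined to nilsystems. Let $[\cdot]$ denote the integer part. We call a function $\mathbb Z\to\mathbb R$ *an admissible generalized linear function* (cf. [BeHM]) if it is obtained from the functions $n\mapsto an$, $a\in\mathbb R$, by addition, multiplication by constants, and the operations $\varphi\mapsto[\varphi+c]$ with $0<c<1$. Examples are $n$ and $\bigl[\sqrt3\,[\sqrt2\,n+\frac12]+\frac13\bigr]$.

*An admissible GL-sequence* in a commutative group $G$ is a sequence $\mathcal T(n)=T_1^{\varphi_1(n)}\cdots T_m^{\varphi_m(n)}$, where $T_i\in G$ and the $\varphi_i$ are integer valued admissible generalized linear functions. The basic case is $\mathcal T(n)=T^n$.

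**Theorem 0.5.** *Let a commutative group $G$ of homeomorphisms act minimally on a compact Hausdorff space $X$, and let $\mathcal T_1,\dots,\mathcal T_d$ be admissible GL-sequences in $G$. Then for any nonempty open $U\subseteq X$ the set*
$$\{n:U\cap\mathcal T_1(n)^{-1}U\cap\dots\cap\mathcal T_d(n)^{-1}U\neq\emptyset\}$$
*is $SG_d^*$.*

This is not a formal consequence of Theorem 0.3, since a set that meets all nil-Bohr$_0$ sets need not be a set of multiple recurrence ([A]). Its combinatorial form sharpens the IP van der Waerden theorem of [FuW]:

**Corollary 0.6.** *For any $d,m\in\mathbb N$ there is an $r$ with the following property. If $\mathbb Z^l$ is colored in $m$ colors, $v_1,\dots,v_d\in\mathbb Z^l$, and $p_1,\dots,p_r\in\mathbb N$, then there is a monochromatic set $\{x,x+nv_1,\dots,x+nv_d\}$ with $n\in SG_d(p_1,\dots,p_r)$.*

If the gaps are allowed to be longer by one, we can also strengthen Theorem 0.1:

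**Theorem 0.7.** *For any $d\in\mathbb N$ and $\delta>0$ there is a $c>0$ with the following property. If $\mathcal T_1,\dots,\mathcal T_d$ are admissible GL-sequences in a commutative group of measure preserving transformations of a probability space $(X,\mu)$, and $\mu(A)\geq\delta$, then the set*
$$\{n:\mu(A\cap\mathcal T_1(n)^{-1}A\cap\dots\cap\mathcal T_d(n)^{-1}A)\geq c\}$$
*is $SG_{d+1}^*$.*

**Corollary 0.8.** *For any $d\in\mathbb N$ and $\delta>0$ there is an $r$ with the following property. If $v_1,\dots,v_d\in\mathbb Z^l$ and $p_1,\dots,p_r\in\mathbb N$, then any subset of $\mathbb Z^l$ of upper Banach density at least $\delta$ contains a set $\{x,x+nv_1,\dots,x+nv_d\}$ with $n\in SG_{d+1}(p_1,\dots,p_r)$.*

None of these recurrence results holds with $SG_{d-1}$ (see Remark 5.2). Thus Theorems 0.3 and 0.5 are sharp. We do not know whether, for $d\geq2$, Theorem 0.7 remains true with $SG_d^*$.

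In Section 2 we adapt the way Bergelson, Leibman and Son ([BeLS]) deal with generalized linear functions. Such a function $\varphi$ is not additive, but when $h$ is taken from a suitable Bohr set, the derivative $\varphi(n+h)-\varphi(n)$ is the same for most $n$. They run their induction on these shifts alone, using a van der Corput inequality valid for an arbitrary finite set of shifts.

We take our shifts from the $d$ residue classes of indices modulo $d$, which we call strands, and use each strand for one differentiation. Sums over suitable long pieces of a strand lie in any prescribed Bohr$_0$ set. This makes admissible functions additive (Proposition 2.2) and starts the induction on nilsystems. The induction step (Lemma 4.1) resembles the principle of [BeLS]: along almost periods of all $(j-1)$-step nilsystems, the derivative of a $j$-step nilsystem is constant. In the measurable setting we apply the van der Corput trick to shifts drawn from one strand at a time.

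Sections 1 and 2 contain preliminary material on strands and on generalized linear functions. In Section 3 we show that the vanishing of one iterated commutator in an enveloping semigroup produces recurrence along $SG_d$ sets. This is applied to nilsystems in Section 4 and to arbitrary minimal systems in Section 5. Sections 6 and 7, which are independent of Sections 3–5, are devoted to Theorem 0.7.

## 1. Strands and sums with gaps

Fix $d\in\mathbb N$. Every positive integer is uniquely of the form $i+ds$ with $i\in\{1,\dots,d\}$ and $s\geq0$. We say that it lies in *strand* $i$ and in *row* $s$. A nonempty finite set is $d$-connected iff it is connected in the graph joining integers at distance at most $d$.

**Lemma 1.1.** *Let $I_s$, $s_0\leq s\leq s_1$, be nonempty subsets of $\{1,\dots,d\}$ such that $I_s\cap I_{s+1}\neq\emptyset$ for $s_0\le s<s_1$. Then the set $\{i+ds:s_0\leq s\leq s_1,\ i\in I_s\}$ is $d$-connected.*

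**Proof.** Two elements of one row are at distance less than $d$. If $i\in I_s\cap I_{s+1}$, then the elements $i+ds$ and $i+d(s+1)$ join row $s$ to row $s+1$. ∎

For a sequence $P$, let $\pi_i(t)=\sum_{0\leq s<t}p_{i+ds}$ be the partial sums along strand $i$. The next lemma allows us to merge rows. Passages to subsequences of this kind are also used in [K].

**Lemma 1.2.** *Let $0\leq t_0<t_1<\cdots$ be integers, and define a sequence $P'$ by*
$$p'_{i+dl}=\pi_i(t_{l+1})-\pi_i(t_l),\qquad 1\leq i\leq d,\ l\geq0.$$
*Then $SG_d(P')\subseteq SG_d(P)$.*

**Proof.** The sets $\beta_{i+dl}=\{i+ds:t_l\leq s<t_{l+1}\}$ are disjoint and $d$-connected, and $p'_u=p(\beta_u)$ for all $u$. So it suffices to show that $\beta_u\cup\beta_v$ is $d$-connected when $0<v-u\leq d$.

If $u$ and $v$ lie in the same row $l$, then both $\beta_u$ and $\beta_v$ meet row $t_l$. Otherwise $u=i+dl$ and $v=i'+d(l+1)$ with $i'\leq i$, and $\min\beta_v-\max\beta_u=d+i'-i\in\{1,\dots,d\}$. ∎

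## 2. Generalized linear functions and Bohr sets

For $v\in\mathbb R^m$ let $\langle v\rangle$ be the representative of $v+\mathbb Z^m$ in $[-\frac12,\frac12)^m$, and let $|v|$ be the maximum norm of $v$. In [BeLS, Section 3] generalized linear functions are read off piecewise linear functions on a torus. For an admissible function, the origin of the torus lies in the interior of one piece:

**Lemma 2.1.** *For any admissible generalized linear functions $\varphi_1,\dots,\varphi_l$ there are $m\in\mathbb N$, $u\in\mathbb R^m$, $\varepsilon\in(0,\frac12)$, numbers $a_j\in\mathbb R$, and linear forms $L_j$ on $\mathbb R^m$ such that*
$$\varphi_j(n)=a_jn+L_j(\langle nu\rangle),\quad j=1,\dots,l,\qquad\text{whenever }|\langle nu\rangle|<\varepsilon.$$

**Proof.** Representations of several functions can be combined by concatenating their vectors $u$ and taking the least $\varepsilon$. Hence it suffices to treat one function, and the representable functions form a vector space containing all the functions $an$.

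Let $\varphi$ be represented by $a,L,u,\varepsilon$, and let $0<c<1$. Put $u'=(u,a)$. If $|\langle nu'\rangle|$ is small enough, then
$$\varphi(n)=\bigl(an-\langle an\rangle\bigr)+\bigl(\langle an\rangle+L(\langle nu\rangle)\bigr),$$
where the first summand is an integer and the second has modulus less than $\min(c,1-c)$. For such $n$ we get $[\varphi(n)+c]=an-\langle an\rangle$, which has the required form. ∎

**Proposition 2.2.** *Let $\mathcal T_1,\dots,\mathcal T_l$ be admissible GL-sequences in a commutative group. For any $d$ and $P$ there is a sequence $P'$ of positive integers such that $SG_d(P')\subseteq SG_d(P)$ and*
$$\mathcal T_j(p'(\alpha))=\prod_{i\in\alpha}\mathcal T_j(p'_i)$$
*for all $j$ and all finite $\alpha\subset\mathbb N$.*

**Proof.** Apply Lemma 2.1 to all the exponents occurring in $\mathcal T_1,\dots,\mathcal T_l$. The sequence $(\pi_1(t)u,\dots,\pi_d(t)u)$ has a convergent subsequence in $(\mathbb R^m/\mathbb Z^m)^d$. Choose $t_0<t_1<\cdots$ along which the convergence is so fast that the sequence $P'$ of Lemma 1.2 satisfies $\sum_i|\langle p'_iu\rangle|<\varepsilon$.

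Then $\langle p'(\alpha)u\rangle=\sum_{i\in\alpha}\langle p'_iu\rangle$ for every finite $\alpha$, and this vector has norm less than $\varepsilon$. So $\varphi(p'(\alpha))=\sum_{i\in\alpha}\varphi(p'_i)$ for each of the exponents $\varphi$. ∎

## 3. Enveloping semigroups and the commutator trick

Let $G$ be a commutative group of homeomorphisms of a compact Hausdorff space $Y$. Let $E$ be its enveloping semigroup, that is, the closure of $G$ in $Y^Y$ with the operation of composition. We will use the following standard facts (see [Au], [HiS]).

- The map $q\mapsto qr$ is continuous for every $r\in E$.
- Every $g\in G$ commutes with all elements of $E$, and the map $q\mapsto gq$ is continuous.
- Every nonempty compact subsemigroup of $E$ contains an idempotent.
- There is an idempotent $e\in E$ for which $eEe$ is a group. (Any minimal idempotent is such.)
- If the action is distal, then $E$ is a group whose unit is the identity map.

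For a decreasing sequence $F=(F_m)$ of nonempty subsets of $G$ put $\lim F=\bigcap_m\overline{F_m}$. This is a nonempty compact subset of $E$.

**Lemma 3.1.** *Let $F,F',F''$ be three such sequences. Assume that for any $m$ and any $a\in F_m$ there is an $m'$ with $aF'_{m'}\subseteq F''_m$. Then $(\lim F)(\lim F')\subseteq\lim F''$.*

**Proof.** Let $q\in\lim F$ and $q'\in\lim F'$. Fix $m$ and an open neighborhood $V$ of $qq'$. Right multiplication by $q'$ is continuous, so $aq'\in V$ for some $a\in F_m$. Choose $m'$ for this $a$. Left multiplication by $a$ is continuous, so $ab\in V$ for some $b\in F'_{m'}$. Thus $V$ meets $F''_m$. ∎

For the rest of the section we fix a subgroup $D$ of $G$, an idempotent $e\in\overline D$ such that $eEe$ is a group, and a sequence $g_1,g_2,\ldots$ in $G$. Inverses of elements of $eEe$ are taken in that group. Put
$$g(\alpha)=\prod_{i\in\alpha}g_i,\qquad \sigma_i(t)=\prod_{0\leq s<t}g_{i+ds}\quad(1\leq i\leq d).$$
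We define the sets of *openings* and of *closings* of strand $i$ by
$$O_i=\bigcap_m\overline{\{\gamma\sigma_i(t)^{-1}:\gamma\in D,\ t\geq m\}},\qquad C_i=\bigcap_m\overline{\{\gamma\sigma_i(t):\gamma\in D,\ t\geq m\}}.$$

Let $I,J\subseteq\{1,\dots,d\}$. *A walk* from $I$ to $J$ consists of subsets $I=I_0,I_1,\dots,I_l=J$ of $\{1,\dots,d\}$ and integer times $0\leq t_1<\dots<t_l$, such that each $I_v$ is obtained from $I_{v-1}$ by adding or removing one element $i_v$, and the sets $I_1,\dots,I_{l-1}$ are nonempty. We allow $l=0$ only if $I=J\neq\emptyset$.

*The value* of a walk is the product of the elements $\sigma_{i_v}(t_v)^{-1}$ over the steps where $i_v$ is added and of the elements $\sigma_{i_v}(t_v)$ over the steps where it is removed. Let $F_m(I,J)$ be the set of products of an element of $D$ and the value of a walk from $I$ to $J$ all of whose times are at least $m$. These sets are nonempty, and we put
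$$W(I,J)=\bigcap_m\overline{F_m(I,J)}.$$
Walks of length zero and one show that $\overline D\subseteq W(I,I)$ for $I\neq\emptyset$, and that
$$O_i\subseteq W(I,I\cup\{i\}),\qquad C_i\subseteq W(I\cup\{i\},I)\qquad\text{whenever } i\notin I.\tag{3.1}$$
The point of (3.1) is that the same opening or closing serves for every such $I$.

**Lemma 3.2.**

(i) *If $J\neq\emptyset$, then $W(I,J)W(J,K)\subseteq W(I,K)$.*

(ii) *Each of the sets $W(I,J)$, $O_i$, $C_i$ is stable under multiplication by elements of $\overline D$ on either side.*

(iii) *If $I,J\neq\emptyset$ and $h\in W(I,J)\cap eEe$, then $h^{-1}\in W(J,I)$.*

(iv) *$W(\emptyset,\emptyset)$ is contained in the closure of $\{\gamma g(\alpha):\gamma\in D,\ \alpha\text{ is $d$-connected}\}$.*

**Proof.** A walk from $I$ to $J\neq\emptyset$ can be continued by any walk from $J$ to $K$ with later times, and the values multiply. So (i) follows from Lemma 3.1. The same lemma, with $F$ or $F'$ the constant sequence $D$, gives (ii).

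For (iii), the set $W(J,I)h$ is nonempty and compact, and by (i) it is a semigroup. Hence it contains an idempotent $f=wh$ with $w\in W(J,I)$. Since $he=h$, we have $fe=f$. Therefore $ef\in eEe$ and $(ef)^2=eff=ef$, which forces $ef=e$. Thus $(ewe)h=ewh=e$, and $h^{-1}=ewe$ lies in $W(J,I)$ by (ii).

For (iv), consider a walk from $\emptyset$ to $\emptyset$. It has $l\geq2$, and its value is $g(\alpha)$ for
$$\alpha=\bigcup_{v=1}^{l-1}\{i+ds:i\in I_v,\ t_v\leq s<t_{v+1}\}.$$
Indeed, a strand $i$ that is added at time $t$ and next removed at time $t'$ contributes $\sigma_i(t)^{-1}\sigma_i(t')=\prod_{t\leq s<t'}g_{i+ds}$. Any two consecutive sets among $I_1,\dots,I_{l-1}$ are nonempty and nested, so $\alpha$ is $d$-connected by Lemma 1.1. ∎

**Proposition 3.3.** *Let $x_i\in O_i\cap eEe$ for $i=1,\dots,d$, and let $y\in C_1\cap eEe$. Define*
$$z_1=yx_1,\qquad z_i=x_iz_{i-1}^{-1}x_i^{-1}z_{i-1},\quad i=2,\dots,d.$$
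*If $z_d=e$, then $e$ lies in the closure of $\{\gamma g(\alpha):\gamma\in D,\ \alpha\text{ is $d$-connected}\}$.*

**Proof.** For $J\subseteq\{2,\dots,d\}$ put
$$H_J=W(\{1\}\cup J,\{1\}\cup J)\cap eEe.$$
This set contains $e$, and by Lemma 3.2(i),(iii) it is a subgroup of $eEe$. We will show by induction on $i$ that

(a) $z_i\in H_J$ for every nonempty $J\subseteq\{i+1,\dots,d\}$;

(b) $z_iz_1^{-1}\in H_\emptyset$.

For $i=1$, (b) is trivial. If $J\subseteq\{2,\dots,d\}$ is nonempty, then $y\in W(\{1\}\cup J,J)$ and $x_1\in W(J,\{1\}\cup J)$ by (3.1), and Lemma 3.2(i) gives (a).

Let $i\geq2$, and let $J\subseteq\{i+1,\dots,d\}$ be arbitrary, possibly empty. Put $I=\{1\}\cup J$. By (a) for $i-1$ we have $z_{i-1}^{-1}\in H_{J\cup\{i\}}$. By (3.1) and Lemma 3.2(iii), $x_i\in W(I,I\cup\{i\})$ and $x_i^{-1}\in W(I\cup\{i\},I)$. Hence
$$x_iz_{i-1}^{-1}x_i^{-1}\in H_J.$$
If $J\neq\emptyset$, multiplying on the right by $z_{i-1}\in H_J$ gives (a). If $J=\emptyset$, multiplying on the right by $z_{i-1}z_1^{-1}\in H_\emptyset$ gives (b).

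Since $z_d=e$, (b) says that $z_1^{-1}\in H_\emptyset$. Therefore
$$e=x_1z_1^{-1}y\in W(\emptyset,\{1\})\,W(\{1\},\{1\})\,W(\{1\},\emptyset)\subseteq W(\emptyset,\emptyset),$$
and Lemma 3.2(iv) applies. ∎

## 4. Nil-Bohr sets

For a nilsystem on $\mathcal G/\Gamma$, let $\mathcal G=\mathcal G_1\supseteq\mathcal G_2\supseteq\cdots$ be the lower central series. We need the following classical facts (see [BeHoK, Section 4] and [HoK3]): the groups $\mathcal G_j$ and $\mathcal G_j\Gamma$ are closed, $\Gamma\cap\mathcal G_j$ is cocompact in $\mathcal G_j$, and every nilsystem is distal.

Choose a representative of each isomorphism class of $d$-step nilsystems, minimal or not, and let $(Y,T)$ be their product. This system is distal, so its enveloping semigroup $E$ is a group. Each $q\in E$ is the limit of a net $T^{n_\lambda}$. Along this net the iterates of any nilsystem of step at most $d$ converge pointwise, and in this way the group $E$ acts on every such nilsystem.

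The next lemma resembles the almost linearity along Bohr sets from [BeLS]. It is related to the nilpotency of enveloping semigroups of nilsystems ([Gl], [D]). The group $\mathcal G^\square$ in its proof is familiar from [GT].

**Lemma 4.1.** *Let $2\leq j\leq d$, and let $q\in E$ act as the identity on every $(j-1)$-step nilsystem. Then on any $j$-step nilsystem $X=\mathcal G/\Gamma$, $q$ acts as the translation by an element of $\mathcal G_j$. In particular, its action on $X$ commutes with that of every element of $E$.*

**Proof.** Let $a\in\mathcal G$ define the system, let $o=\Gamma\in X$, and let $q=\lim T^{n_\lambda}$. Since $q$ acts trivially on the $(j-1)$-step nilsystem $\mathcal G/\mathcal G_j\Gamma$, we have $qo=co$ for some $c\in\mathcal G_j$.

Put
$$\mathcal G^\square=\{(g,gh):g\in\mathcal G,\ h\in\mathcal G_2\},\qquad \Gamma^\square=\mathcal G^\square\cap(\Gamma\times\Gamma),\qquad \Delta=\{(g,g):g\in\mathcal G_j\}.$$
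The group $\Gamma^\square$ is cocompact in $\mathcal G^\square$, because $\Gamma$ is cocompact in $\mathcal G$ and $\Gamma\cap\mathcal G_2$ is cocompact in $\mathcal G_2$. So $\mathcal G^\square/\Gamma^\square$ is identified with the closed subset $\mathcal G^\square(o,o)$ of $X\times X$.

If $g\in\mathcal G$, $h\in\mathcal G_2$, $g'\in\mathcal G_i$ and $h'\in\mathcal G_{i+1}$, then the commutator of $gh$ and $g'h'$ is congruent modulo $\mathcal G_{i+2}$ to the commutator of $g$ and $g'$. By induction, the $i$-th term of the lower central series of $\mathcal G^\square$ lies in $\{(g,gh):g\in\mathcal G_i,\ h\in\mathcal G_{i+1}\}$. For $i=j$ this set is $\Delta$. The subgroup $\Delta$ is closed and central, and $\Delta\cap\Gamma^\square$ is cocompact in it. Thus any translation of $X^\square=\mathcal G^\square/\Delta\Gamma^\square$ is a $(j-1)$-step nilsystem.

Now let $g\in\mathcal G$. The element $b=(a,g^{-1}ag)$ lies in $\mathcal G^\square$, and
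$$\lim_\lambda b^{n_\lambda}(o,o)=\bigl(co,\ g^{-1}q(go)\bigr).$$
Since $q$ acts trivially on $X^\square$ with the translation by $b$, this point lies in $\Delta(o,o)$. Its two coordinates are therefore equal, and $q(go)=gco=c(go)$.

So $q$ is the translation by $c$. This map is continuous and commutes with the translation by $a$, hence with every pointwise limit of its powers. ∎

**Proof of Theorem 0.3.** Let $P$ be given. We apply Proposition 3.3 with $G=\{T^n:n\in\mathbb Z\}$, $D=\{\mathrm{id}\}$, $e=\mathrm{id}$, and $g_i=T^{p_i}$. Taking all limits along one nonprincipal ultrafilter on $\mathbb N$, put
$$x_i=\lim_tT^{-\pi_i(t)}\in O_i,\quad i=1,\dots,d,\qquad y=\lim_tT^{\pi_1(t)}\in C_1.$$

A 1-step nilsystem is a rotation of a compact abelian group, and on it $x_1$ and $y$ act as rotations by mutually inverse elements. So $z_1=yx_1$ acts trivially on all 1-step nilsystems. If $z_{i-1}$ acts trivially on all $(i-1)$-step nilsystems, then by Lemma 4.1 the commutator $z_i$ acts trivially on all $i$-step nilsystems. Hence $z_d=\mathrm{id}$.

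By Proposition 3.3, the identity map of $Y$ lies in the pointwise closure of $\{T^n:n\in SG_d(P)\}$. In particular, for any $d$-step nilsystem $(X,a)$, any $x\in X$, and any neighborhood $U$ of $x$, there is an $n\in SG_d(P)$ with $a^nx\in U$. ∎

**Proof of Corollary 0.4.** A piecewise Nil$_d$ Bohr$_0$ set is piecewise $SG_d^*$ by Theorem 0.3. Conversely, let $\Lambda$ be piecewise $SG_d^*$. Given intervals with lengths tending to infinity, pass to long subintervals on which $\Lambda$ contains some $SG_d^*$ set. Then apply Theorem 0.2 to that set and those subintervals. ∎

## 5. Topological multiple recurrence along sums with gaps

A general minimal system has no nilpotent structure. We will instead make the commutator $z_d$ vanish one coordinate at a time in a Cartesian power of the enveloping semigroup. The use of a diagonal minimal idempotent in such a power comes from the algebraic proof of van der Waerden's theorem in [BeFHK].

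**Theorem 5.1.** *Let a commutative group $G_0$ of homeomorphisms act minimally on a compact Hausdorff space $X$. Let $T_{j,i}\in G_0$ for $0\leq j\leq d$ and $i\in\mathbb N$, and put $T_j(\alpha)=\prod_{i\in\alpha}T_{j,i}$. Then for any nonempty open $U\subseteq X$ there is a $d$-connected $\alpha$ with*
$$\bigcap_{j=0}^dT_j(\alpha)^{-1}U\neq\emptyset.$$

**Proof.** Let $E_0$ be the enveloping semigroup of $G_0$, and let $u\in E_0$ be an idempotent for which $uE_0u$ is a group. The group $G=G_0^{d+1}$ acts on $Y=X^{d+1}$, with enveloping semigroup $E=E_0^{d+1}$. We number the coordinates from $0$ to $d$.

Let $D$ be the diagonal of $G$, let $e=(u,\dots,u)$, and let $g_i=(T_{0,i},\dots,T_{d,i})$. Then $\overline D$ is the diagonal of $E$, and $eEe=(uE_0u)^{d+1}$ is a group. So we are in the setting of Section 3.

Write $\sigma_i(t)=(\sigma_{i,0}(t),\dots,\sigma_{i,d}(t))$. Taking all limits along one nonprincipal ultrafilter, put
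$$x_1'=\lim_t\bigl(\sigma_{1,0}(t)\sigma_{1,j}(t)^{-1}\bigr)_{j=0}^d,\qquad y'=\lim_t\bigl(\sigma_{1,1}(t)^{-1}\sigma_{1,j}(t)\bigr)_{j=0}^d,$$
$$x_i'=\lim_t\bigl(\sigma_{i,i}(t)\sigma_{i,j}(t)^{-1}\bigr)_{j=0}^d,\qquad i=2,\dots,d.$$
Then $x_i'\in O_i$ for all $i$, and $y'\in C_1$. For $i\geq2$, coordinate $i$ of $x_i'$ is the identity. With $q=\lim_t\sigma_{1,0}(t)\sigma_{1,1}(t)^{-1}$ we have
$$x_1'=(\mathrm{id},q,\dots),\qquad y'=(q,\mathrm{id},\dots).$$

Let $v$ be the inverse of $uqu$ in $uE_0u$, and put
$$x_i=ex_i'e,\qquad y=ey'e\cdot(v,\dots,v).$$
By Lemma 3.2(ii), $x_i\in O_i\cap eEe$ and $y\in C_1\cap eEe$. Coordinates $0$ and $1$ of $z_1=yx_1$ are $(uqu)v=u$ and $v(uqu)=u$.

Assume that $i\ge 2$ and that coordinates $0,\dots,i-1$ of $z_{i-1}$ equal $u$. Then the same coordinates of the commutator $z_i$ equal $u$. So does its coordinate $i$, because coordinate $i$ of $x_i$ is $u$. By induction, $z_d=e$.

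Since $u$ commutes with $G_0$ and the action is minimal, there is an $\omega\in X$ with $u\omega\in U$. The set of all $(q_0,\dots,q_d)\in E$ with $q_j\omega\in U$ for every $j$ is an open neighborhood of $e$. By Proposition 3.3 there are $\gamma\in G_0$ and a $d$-connected $\alpha$ such that $T_j(\alpha)\gamma\omega\in U$ for $j=0,\dots,d$. ∎

**Proof of Theorem 0.5.** Given $P$, choose $P'$ by Proposition 2.2. Apply Theorem 5.1 with $T_{0,i}=\mathrm{id}$ and $T_{j,i}=\mathcal T_j(p'_i)$ for $j\geq1$, and take $n=p'(\alpha)$. ∎

**Proof of Corollary 0.6.** Let $Z$ be the free abelian group with basis $b_{j,i}$, $1\leq j\leq d$, $i\in\mathbb N$. Put $b_j(\alpha)=\sum_{i\in\alpha}b_{j,i}$. The group $Z$ acts by shifts on the compact space of its $m$-colorings.

Given a coloring, apply Theorem 5.1 to a minimal subset of its orbit closure. Take $T_{0,i}$ to be the identity, $T_{j,i}$ the shift by $b_{j,i}$, and $U$ a nonempty set defined by prescribing the color of $0$. It follows that the given coloring has a monochromatic set $\{x,x+b_1(\alpha),\dots,x+b_d(\alpha)\}$ with $\alpha$ $d$-connected.

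For fixed $x$ and $\alpha$ this is an open condition on the coloring. By compactness, one can always take $\alpha\subseteq\{1,\dots,r\}$, where $r$ depends only on $d$ and $m$. It remains to pull the coloring of $\mathbb Z^l$ back to $Z$ by a homomorphism sending $b_{j,i}$ to $p_iv_j$ for $i\leq r$. ∎

**Remark 5.2.** Let $d\geq2$, let $\theta$ be irrational, and let $\Lambda$ be the set of $n$ for which $\theta n^d$ is at distance less than $1/8$ from $\mathbb Z$. This is a Nil$_d$ Bohr$_0$ set.

Suppose it were $SG_{d-1}^*$. By Theorem 0.2 it would contain a Nil$_{d-1}$ Bohr$_0$ set on arbitrarily long intervals. On these intervals $e^{2\pi i\theta n^d}$ would correlate with a nonnegative $(d-1)$-step nilsequence that has positive mean and is supported on that set. This is impossible: the $d$-th uniformity seminorm of $e^{2\pi i\theta n^d}$ vanishes along any intervals with lengths tending to infinity, so this sequence is orthogonal to all $(d-1)$-step nilsequences ([HoK2]). Hence $\Lambda$ misses some $SG_{d-1}$ set.

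Now partition $\mathbb R/\mathbb Z$ into sufficiently short arcs, and color $x\in\mathbb Z$ by the arc containing $\theta x^d/d!$. Taking the $d$-th difference shows that any monochromatic progression $x,x+n,\dots,x+dn$ has $n\in\Lambda$. So $SG_{d-1}$ sets are also insufficient in Theorems 0.5 and 0.7 and their corollaries.

## 6. Random words and the van der Corput trick

In this section and the next, $k\geq2$ is fixed, and strands and rows are taken modulo $k$. Let $T_{j,i}$, $1\leq j\leq k$, $i\in\mathbb N$, be commuting invertible measure preserving transformations of a probability space $(X,\mu)$, and let $A\subseteq X$ be measurable. Put
$$T_j(\alpha)=\prod_{i\in\alpha}T_{j,i},\qquad \Phi(\alpha)=\mu\Bigl(\bigcap_{j=1}^kT_j(\alpha)^{-1}A\Bigr).$$
We will show that, on average, $\Phi$ does not notice whether a gap in $\alpha$ is bridged, provided the gap is surrounded by suitable random patterns. All random variables below take finitely many values.

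The following form of the van der Corput trick rests on the box norm inequality, which goes back to [BaNS].

**Lemma 6.1.** *Let $\xi_1,\dots,\xi_k$ be independent random variables, and let $\psi$ be a real function of them. Let $\beta$ be a fixed finite subset of $\mathbb N$, and for each $j$ let $\alpha_j$ be a finite subset of $\mathbb N$ depending only on $\xi_j$. Assume that $\beta,\alpha_1,\dots,\alpha_k$ are always pairwise disjoint. Then*
$$\bigl|\mathbb E\,\psi(\xi_1,\dots,\xi_k)\,\Phi(\beta\cup\alpha_1\cup\dots\cup\alpha_k)\bigr|^{2^k}\leq\mathbb E\prod_{\epsilon\in\{0,1\}^k}\psi(\xi_1^{\epsilon_1},\dots,\xi_k^{\epsilon_k}),$$
*where the $\xi_j^0,\xi_j^1$ are mutually independent copies of the $\xi_j$.*

**Proof.** Write $\Phi$ as an integral, and change the variable by the measure preserving transformation $\prod_iT_i(\alpha_i)^{-1}$. This gives
$$\Phi(\beta\cup\alpha_1\cup\dots\cup\alpha_k)=\int_X\prod_{j=1}^kf_j\,d\mu,\qquad f_j(x)=1_A\Bigl(T_j(\beta)\prod_{i\neq j}T_j(\alpha_i)T_i(\alpha_i)^{-1}x\Bigr).$$
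Here $|f_j|\leq1$, and $f_j$ does not depend on $\xi_j$.

Fix $x$, and apply Schwarz's inequality $k$ times to $\mathbb E\,\psi\prod_jf_j(x)$. At step $j$, the product of all the copies of $f_j(x)$ then present does not depend on $\xi_j$. It is discarded at the cost of squaring and of replacing $\xi_j$ by two independent copies. After $k$ steps we find that $|\mathbb E\,\psi\prod_jf_j(x)|^{2^k}$ is at most the right hand side in the statement. Take the $2^k$-th root and integrate over $x$. ∎

*A letter* is a subset of $\{1,\dots,k\}$, and *a word* is a finite sequence of letters. Inside a word, the symbol $\emptyset$ stands for the letter which is the empty set. We call a word *solid* if this letter does not occur in it.

For a word $w=I_1\cdots I_m$ and a tuple $\mathbf t$ of integers $0\leq t_0<\dots<t_{2m+1}$, let $\alpha(w,\mathbf t)$ consist of

- all elements of the rows $s$ with $t_{2l}\leq s<t_{2l+1}$, for $0\leq l\leq m$;
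- the elements $j+ks$ with $j\in I_l$ and $t_{2l-1}\leq s<t_{2l}$, for $1\leq l\leq m$.

If $w$ is solid, then $\alpha(w,\mathbf t)$ is $k$-connected by Lemma 1.1. If all entries of $\mathbf t$ are less than all entries of $\mathbf t'$, then
$$\alpha(w,\mathbf t)\cup\alpha(w',\mathbf t')=\alpha\bigl(w\,\emptyset\,w',(\mathbf t,\mathbf t')\bigr).\tag{6.1}$$
For an infinite sequence $\tau$ of integers $0\leq\tau_0<\tau_1<\cdots$ and a word $w$ of length $m$, put
$$\Psi_\tau(w)=\Phi\bigl(\alpha(w,(\tau_0,\dots,\tau_{2m+1}))\bigr).$$

**Proposition 6.2.** *For any $\eta>0$ there are independent random solid words $L$ and $R$, with distributions depending only on $k$ and $\eta$, such that for any $\tau$ and any words $v,v'$,*
$$\bigl|\mathbb E\,\Psi_\tau(v\,L\,\emptyset\,R\,v')-\mathbb E\,\Psi_\tau(v\,L\,\{1\}\,R\,v')\bigr|\leq\eta.$$

The construction is modeled on the lower bounds for set disjointness and for pointer jumping in multiparty communication complexity ([LeS], [VW]).

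**Proof.** Let $N$ be a large integer. We build a random ordered tree with levels $k,k-1,\dots,1$, with the root on level $k$ and the leaves on level $1$. Each vertex on a level $j\geq2$ independently receives a uniformly distributed pair $(a,b)\in\{1,\dots,N\}^2$. It has $a+b+1$ children, and *points* to the child number $a+1$. Each leaf independently receives a uniformly distributed sign $\pm1$.

We assign a letter to each leaf. The letter contains $1$ iff the sign of the leaf is $-1$. For $j\geq2$, it contains $j$ iff the path from the root to the leaf does not follow the pointer at its vertex on level $j$. Let $V$ be the word obtained by reading the leaves from left to right.

Exactly one leaf, *the marked leaf*, is reached by following all the pointers. Let $\psi$ be its sign. Its letter $I$ is $\emptyset$ if $\psi=1$ and is $\{1\}$ if $\psi=-1$. All other letters are nonempty. Write $V=L\,I\,R$, so that $L$ and $R$ are solid.

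The word $L$ is determined by the numbers $a$ along the marked path and the subtrees to the left of that path. The word $R$ is determined by the numbers $b$ along the path and the subtrees to its right. Hence $L$, $\psi$ and $R$ are independent, and the difference to be estimated equals $2\,\mathbb E\,\psi\,\Psi_\tau(vVv')$.

Condition on the shape of the tree, that is, on the sums $a+b$ at all the vertices. The length of $V$ is then fixed, and all the pointers and signs are independent. Let $\xi_1$ be the collection of signs, and for $j\geq2$ let $\xi_j$ be the collection of pointers on level $j$.

Consider the set that defines $\Psi_\tau(vVv')$. Let $\alpha_j$ be its part lying in strand $j$ and in the rows $\tau_{2l-1}\leq s<\tau_{2l}$, where $l$ runs over the positions of the letters of $V$. Then $\alpha_j$ depends only on $\xi_j$, and the remaining part $\beta$ of the set is fixed. We apply Lemma 6.1 and then average over the shape. By Jensen's inequality,
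$$\bigl|\mathbb E\,\psi\,\Psi_\tau(vVv')\bigr|^{2^k}\leq\mathbb E\prod_{\epsilon\in\{0,1\}^k}\psi(\xi_1^{\epsilon_1},\dots,\xi_k^{\epsilon_k}),\tag{6.2}$$
where the copies live on the same tree and are independent given its shape.

For $\epsilon'=(\epsilon_2,\dots,\epsilon_k)$, let $\ell(\epsilon')$ be the leaf marked by the pointers $\xi_2^{\epsilon_2},\dots,\xi_k^{\epsilon_k}$. The product in (6.2) equals
$$\prod_{\epsilon'}\xi_1^0(\ell(\epsilon'))\,\xi_1^1(\ell(\epsilon')).$$
Its average over the signs is zero unless $\ell(0)=\ell(\epsilon')$ for some $\epsilon'\neq0$. In that case, for some $j\geq2$, the pointers $\xi_j^0$ and $\xi_j^1$ agree at the vertex on level $j$ of the path to $\ell(0)$.

This vertex is determined by the data on the levels above $j$. Given these data, its pair $(a,b)$ is uniformly distributed. Let $\nu(s)$ be the number of pairs with $a+b=s$. Then the two pointers agree with probability
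$$\sum_{s=2}^{2N}\frac{\nu(s)}{N^2}\cdot\frac1{\nu(s)}<\frac2N.$$
So the right hand side of (6.2) is at most $2k/N$. It remains to choose $N$ with $2(2k/N)^{1/2^k}\leq\eta$. ∎

## 7. Measurable multiple recurrence along sums with gaps

We keep the notation of Section 6. The density Hales–Jewett theorem ([FuK2]) states that for any $k$ and $\delta>0$ there is an $n$ such that every subset of $\{1,\dots,k\}^n$ of density at least $\delta/2$ contains a combinatorial line. Here is its well known consequence:

**Lemma 7.1.** *Let $n$ be as above, let $c_0=\delta/(2(k+1)^n)$, and let $\mu(A)\geq\delta$. For any disjoint finite sets $\beta_1,\dots,\beta_n\subset\mathbb N$ there is a nonempty $K\subseteq\{1,\dots,n\}$ with $\Phi\bigl(\bigcup_{i\in K}\beta_i\bigr)\geq c_0$.*

**Proof.** For $\mathbf j\in\{1,\dots,k\}^n$ put $A_{\mathbf j}=\bigl(\prod_iT_{j_i}(\beta_i)\bigr)^{-1}A$. The points lying in at least $\delta k^n/2$ of these sets form a set of measure at least $\delta/2$. For each such point $x$, the set $\{\mathbf j:x\in A_{\mathbf j}\}$ contains a combinatorial line.

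There are fewer than $(k+1)^n$ lines. So for one of them the intersection of the corresponding $k$ sets $A_{\mathbf j}$ has measure at least $c_0$. If $K$ is the set of variable coordinates of this line, then by commutativity and the invariance of $\mu$ that measure equals $\Phi\bigl(\bigcup_{i\in K}\beta_i\bigr)$. ∎

**Theorem 7.2.** *There are $r\in\mathbb N$ and $c>0$, depending only on $k$ and $\delta$, such that whenever $\mu(A)\geq\delta$ there is a $k$-connected $\alpha\subseteq\{1,\dots,r\}$ with $\Phi(\alpha)\geq c$.*

**Proof.** Take $n$ and $c_0$ from Lemma 7.1, and put $c=c_0/2^{n+1}$ and $\eta=c/n$. Let $L$ and $R$ be given by Proposition 6.2. Let $M$ bound their lengths, and put $Q=n(4M+2)$.

For each $m$ with $2m+2\leq Q$, color an increasing $(2m+2)$-tuple $\mathbf t$ by the list of the numbers $[\Phi(\alpha(w,\mathbf t))/\eta]$, where $w$ runs over the words of length $m$. The number of colors is bounded in terms of $k$ and $\delta$. By Ramsey's theorem, applied for each $m$ in turn, there is an $r_0=r_0(k,\delta)$ such that $\{0,\dots,r_0\}$ contains a set $\{\tau_0<\dots<\tau_{Q-1}\}$ homogeneous for all these colorings. Extend it to an infinite increasing sequence $\tau$. Then
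$$|\Phi(\alpha(w,\mathbf t))-\Psi_\tau(w)|\leq\eta\tag{7.1}$$
whenever the entries of $\mathbf t$ are among $\tau_0,\dots,\tau_{Q-1}$. Put $r=kr_0$.

Let $L_1,\dots,L_n$ and $R_1,\dots,R_n$ be mutually independent copies of $L$ and $R$, and put $w_i=R_iL_i$. Divide $\tau_0,\dots,\tau_{Q-1}$ into $n$ consecutive groups of $4M+2$ elements. Let $\mathbf t^i$ be the initial segment of the $i$-th group whose length fits the word $w_i$, and put $\beta_i=\alpha(w_i,\mathbf t^i)$. These sets are disjoint.

By Lemma 7.1, the sum of $\Phi\bigl(\bigcup_{i\in K}\beta_i\bigr)$ over the nonempty $K\subseteq\{1,\dots,n\}$ is always at least $c_0$. So there is a fixed $K=\{i_1<\dots<i_q\}$ with
$$\mathbb E\,\Phi\Bigl(\bigcup_{i\in K}\beta_i\Bigr)\geq c_0/2^n=2c.$$
By (6.1) and (7.1),
$$\mathbb E\,\Psi_\tau\bigl(R_{i_1}L_{i_1}\,\emptyset\,R_{i_2}L_{i_2}\,\emptyset\cdots\emptyset\,R_{i_q}L_{i_q}\bigr)\geq2c-\eta.$$

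We now replace the $q-1$ letters $\emptyset$ by $\{1\}$, one at a time. The $l$-th of them stands between $L_{i_l}$ and $R_{i_{l+1}}$. Conditioning on all the other random words and applying Proposition 6.2, we see that each replacement changes the expectation by at most $\eta$. Hence
$$\mathbb E\,\Psi_\tau\bigl(w_{i_1}\{1\}\,w_{i_2}\{1\}\cdots\{1\}\,w_{i_q}\bigr)\geq2c-n\eta=c.$$

So some value $w$ of this random word has $\Psi_\tau(w)\geq c$. The word $w$ is solid, and its length $m$ satisfies $2m+2\leq Q$. Thus $\alpha=\alpha(w,(\tau_0,\dots,\tau_{2m+1}))$ is $k$-connected, is contained in $\{1,\dots,r\}$, and has $\Phi(\alpha)\geq c$. ∎

**Proof of Theorem 0.7.** Let $k=d+1$. Given $P$, use Proposition 2.2, with $k$ in place of $d$, to obtain $P'$. Apply Theorem 7.2 with $T_{j,i}=\mathcal T_j(p'_i)$ for $j\leq d$ and $T_{k,i}=\mathrm{id}$. The number $p'(\alpha)$ lies in $SG_{d+1}(P)$ and in the set from the statement. ∎

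**Proof of Corollary 0.8.** Let $\Lambda\subseteq\mathbb Z^l$ have upper Banach density at least $\delta$. Furstenberg's correspondence principle (see [Fu]) gives a measure preserving action $(S^v)_{v\in\mathbb Z^l}$ on a probability space and a set $A$ with $\mu(A)\geq\delta$ that have the following property: for finite $F\subset\mathbb Z^l$, if $\mu\bigl(\bigcap_{v\in F}S^{-v}A\bigr)>0$, then $\Lambda$ contains a translate of $F$.

Take $r$ from Theorem 7.2 with $k=d+1$. Apply that theorem with $T_{j,i}=S^{p_iv_j}$ for $j\leq d$ and $i\leq r$, and with all the other $T_{j,i}$ equal to the identity. ∎
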